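\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\cind}{c-ind}
\def\Loc{\mathrm{Loc}} \def\Isoc{\mathrm{Isoc}}
\def\Gh{\hat G} \def\Th{\hat T} \def\Bh{\hat B} \def\gh{\hat{\mathfrak g}}
\def\af{\mathfrak a} \def\cf{\mathfrak c} \def\If{\mathfrak I}
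\def\Cc{\mathcal C} \def\Hc{\mathcal H} \def\Oc{\mathcal O}
\def\Sc{\mathcal S} \def\Fc{\mathcal F}
\def\TT{\mathbb T} \def\XX{\mathbb X} \def\ZZ{\mathbb Z}

\begin{document}
\title{Algebraic cycles on the basic locus of Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the span of the classes of all algebraic cycles on the basic locus of a Shimura variety of Hodge type with hyperspecial level, in the part of the cohomology belonging to a very regular Satake parameter. It is a sum of weight spaces, indexed by the weights of $V_\mu$ in an explicit cone. For a basic class of arbitrary defect, the part spanned by the irreducible components is governed by the weight in the Chen--Zhu conjecture. This gives cases of the Tate conjecture in non-tempered cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

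\section{Introduction}

Fix an odd prime $p$ and a prime $\ell\ne p$. We write $F=\mathbb Q_p$, denote the Frobenius by $\sigma$, and take cohomology with coefficients in $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$. Consider a Shimura datum of Hodge type whose group $G$ is unramified over $F$, and a neat level $K^pK_p$ with $K_p$ hyperspecial. Let $S$ be the geometric special fibre of the integral canonical model at a place with residue field $\mathbb F_{p^f}$, and let $d=\dim S$. We fix a maximal torus and a Borel subgroup $T\subset B\subset G$ over $\ZZ_p$, with absolute Weyl group $W$ and dual groups $\Th\subset\Bh\subset\Gh$.

The Newton strata of $S$ are indexed by $B(G,\mu)$ for a minuscule coweight $\mu$. Let $V_\mu$ be the corresponding representation of $\Gh$, and let $b\in B(G,\mu)$ be the basic class. The basic locus $S^b$ is projective and is uniformised by the affine Deligne--Lusztig variety $X_\mu(b)$. It has pure dimension $\frac12(d-\defect(b))$, where $\defect(b)=\rk_FG-\rk_FJ_b$.

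Chen and Zhu conjectured that the $J_b(F)$-orbits of irreducible components of $X_\mu(b)$ index a basis of a weight space $V_\mu(\lambda_G(b))$. Here $\lambda_G(b)\in\XX:=X^*(\Th^\sigma)$ is the best integral approximation of the Newton point, defined by Hamacher and Viehmann \cite{HV}. They proved an upper bound and several cases for minuscule $\mu$, and the conjecture was then proved by Zhou and Zhu \cite{ZZ} and by Nie \cite{Nie}.

The reason for counting these components is the Tate conjecture. Suppose that $\defect(b)=0$. Xiao and Zhu \cite{XZ}, extending \cite{TX,HTX}, showed that the cycle class map on components is injective at general Satake parameters. Using the trace formula they deduced that for certain Shimura varieties it reaches all Tate classes at sufficiently general parameters. See \cite{vdH} for an extension to splitting models. Their proof computes an intersection matrix. When $\defect(b)>0$, as for every Siegel variety, the components have dimension less than $d/2$ and there is no such matrix. In this paper we treat arbitrary defect and cycles of every dimension.

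To state the result, identify the spherical Hecke algebra at $p$ with $\TT=\Oc(\Gh\sigma)^{\Gh}$. For $s\in\Th\sigma$ let $H^*_c(S)_s$ be the generalised eigenspace with Satake parameter $s$. Let $\Pi_s\subset\XX$ be the set of weights of $\Th^\sigma$ on the $p$-eigenspace of $\Ad(s)$ in $\gh=\operatorname{Lie}\Gh$. For split $G$ this is the set of roots $\alpha$ with $\alpha(s)=p$.

\begin{definition}
We call $s$ \emph{very regular} if its centraliser in $\Gh$ is $\Th^\sigma$, and $\Pi_s$ consists of restrictions of simple roots of some $\sigma$-stable Borel subgroup containing $\Th$.
\end{definition}

Let $\af=(X_*(T_{\rm ad})\otimes\mathbb R)^\sigma$. We map $\XX=X_*(T)_\sigma$ to $\af$ by averaging, and suppress this map from the notation. For very regular $s$ put
\[
\cf_s=\Big\{\sum_{\alpha\in\Pi_s}c_\alpha\alpha \ \Big|\ c_\alpha\ge0\Big\}\subset\af,\qquad \hgt\Big(\sum_{\alpha\in\Pi_s} c_\alpha\alpha\Big)=\sum_{\alpha\in\Pi_s} c_\alpha .
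\]
The action of $\TT$ on $H_c^*(S)$ extends to $(\Oc(\Gh\sigma)\otimes\End V_\mu)^{\Gh}$. As we recall in Section~\ref{secweights}, this gives a decomposition
\begin{equation}\label{eqweights}
H^*_c(S)_s=\bigoplus_{\lambda\in\XX}H^*_c(S)_{s,\lambda},\qquad H^*_c(S)_{s,\lambda}=V_\mu(\lambda)^\vee\otimes M_{s,\lambda}^*,
\end{equation}
with graded multiplicity spaces $M^*_{s,\lambda}$. The eigenvalues of the geometric Frobenius on the $\lambda$-part are $p^{fd/2}$ times eigenvalues of $s^f$ on $V_\mu(\lambda)$. If these separate the weights, then \eqref{eqweights} is determined by Frobenius alone.

\begin{theorem}\label{thmmain}
Let $s$ be very regular. The following subspaces of $H^*_c(S)_s$ are equal.
\begin{enumerate}
\item The classes of algebraic cycles with $\Lambda$-coefficients supported on $S^b$.
\item The classes in the image of the Gysin map $H_{2d-*}(S^b)\to H^*_c(S)$.
\item The sum $\displaystyle\bigoplus_{\lambda\in\cf_s}H_c^{d+2\hgt\lambda}(S)_{s,\lambda}$.
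\end{enumerate}
If $S$ is proper, the last space is all of $\bigoplus_{\lambda\in\cf_s}H^*(S)_{s,\lambda}$.
\end{theorem}

The lowest degree in this sum explains the global role of $\lambda_G(b)$.

\begin{corollary}\label{corcomp}
Let $s$ be very regular. If no weight of $V_\mu$ lies in the real span of $\Pi_s$, then all cycles on $S^b$ have zero component in $H^*_c(S)_s$. Otherwise there is a unique weight $\lambda_s\in\cf_s$ of $V_\mu$ of minimal height. It is $W^\sigma$-conjugate to $\lambda_G(b)$, and the $s$-part of the span of the irreducible components of $S^b$ is $H_c^{d+\defect(b)}(S)_{s,\lambda_s}$.
\end{corollary}

\begin{corollary}\label{cortate}
Let $S$ be proper, $s$ very regular and $a\equiv d\pmod 2$. Assume that $\lambda\in\cf_s$ whenever some eigenvalue of $s^f$ on $V_\mu(\lambda)$ is $p^{fa/2}$ times a root of unity. Then every Tate class in $H^{d+a}(S)_s$ is the class of a cycle on $S^b$.
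\end{corollary}

\begin{example}
Take a unitary similitude group of signature $(m,n-m)$ for an imaginary quadratic field in which $p$ splits. Here very regular means that the $n$ eigenvalues of $s$ are distinct. Suppose that $n=ek$, $m=er$, and that the eigenvalues are
\[
z_ip^{(k-1)/2},\ z_ip^{(k-3)/2},\ \dots,\ z_ip^{(1-k)/2}\qquad(1\le i\le e)
\]
with distinct $z_i$ of absolute value $1$. This is the shape of the parameter of a Speh representation. A weight of $V_\mu$ consists of $e$ words of length $k$ in $0$ and $1$. It lies in $\cf_s$ if and only if each word is a rational Dyck word: it has $r$ ones, and for every $j$ at least $jr/k$ of them are among the first $j$ letters.

If $r=1$ and $S$ is proper, the theorem says that all of $H^{d+m(k-1)}(S)_s$ is spanned by components of $S^b$. For $e=1$ and $\gcd(m,n)=1$ the same Dyck words index the cells of $X_\mu(b)$ in \cite{HV}.
\end{example}

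\begin{remark}
\begin{enumerate}
\item[(a)] Very regularity allows $s$ to be non-tempered, and it allows multiplicative relations among the eigenvalues. For split $G$ it holds as soon as $s$ has trivial stabiliser in $W$ and no root takes a root of unity as its value at $s$. Indeed, the sum of the root vectors for $\Pi_s$ then has a regular Jacobson--Morozov cocharacter in the Levi subgroup spanned by $\Pi_s$. It is distinguished there, hence even, hence principal.
\item[(b)] Some hypothesis on $s$ is necessary. For a compact Picard modular surface at an inert prime, $S^b$ is the support of an ample divisor, so it supports all of $H^3$. We prove nothing about parameters that are not very regular. Nor do we obtain the full Tate conjecture, since classes of degree less than $d$ never come from $S^b$.
\item[(c)] No trace formula or classification of automorphic representations is used. We rely on Zhu's unipotent categorical local Langlands correspondence \cite{Zhu} and on the Igusa sheaf of Yang and Zhu \cite{YZ}, which is built on \cite{DHKZ}. The statements taken from these preprints are collected in Section~\ref{secisoc}.
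\item[(d)] The use of Artin vanishing on Igusa varieties goes back to Caraiani and Scholze \cite{CS}. The coordinates of Lemma~\ref{lemlocal} appear for the trivial parameter in \cite{Han}. Bertoloni Meli and Koshikawa \cite{BMK} describe a spectral notion of basic sheaves by weight conditions. Ordering weights by their distance from the origin is familiar from semiorthogonal decompositions of quotient stacks, as in \cite{SVdB}. Dyck paths also occur in Kret's computation of Frobenius traces on basic loci \cite{Kret}.
\end{enumerate}
\end{remark}

For positive defect the cycle class map has a kernel, already for modular curves. On the $\lambda_s$-part this kernel is caused by forms which are new at $p$.

\begin{proposition}\label{propinj}
Assume that $\lambda_s$ is defined. Let $\mathfrak m$ be a maximal ideal of a commutative algebra of prime-to-$p$ Hecke operators. Suppose that $\defect(b)=0$, or that every composition factor with parameter $s$ of the compactly supported cohomology at Iwahori level, localised at $\mathfrak m$, is a spherical module of the Iwahori--Hecke algebra. Then the Gysin map is bijective on the $(\mathfrak m,s,\lambda_s)$-parts.
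\end{proposition}

The proof of Theorem~\ref{thmmain} is essentially local. To each unit cube with edges in $\Pi_s$ we attach coherent sheaves on the stack of Langlands parameters. Certain cubes correspond to superbasic classes of Levi subgroups, and in Section~\ref{secsb} we show that their sheaves are extensions by zero from single Newton strata. In Section~\ref{secred} we filter the sheaf that computes $H_c^*(S)_{s,\lambda}$ by such pieces. For $\lambda\in\cf_s$, the non-basic pieces contribute only in degrees less than $d+2\hgt\lambda$.

\section{Sheaves on the stack of isocrystals}\label{secisoc}

From here until the end of Section~\ref{secsb}, $b$ denotes an arbitrary element of $B(G)$. Fix an inner product on $X_*(T_{\rm ad})\otimes\mathbb R$ invariant under $W$ and $\sigma$. It defines a metric on the reduced building, and $|\nu_b|=0$ exactly when $b$ is basic. An object is \emph{built from} a family of objects if it lies in the closure of the family under extensions. Shifts are allowed only where they are indicated.

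\subsection{Newton strata}
By \cite{Zhu}, the category of $\Lambda$-sheaves on $\Isoc=LG/\Ad_\sigma LG$ is glued from the derived categories of smooth representations of the groups $J_b(F)$. There are functors $i_b^*,i_b^!,i_{b!},i_{b*}$ with the usual properties, and the basic strata are closed. We normalise the identification on the stratum $b$ by the shift $[-\langle2\rho,\nu_b\rangle]$. Let $\delta_b=\cind_{I_b}^{J_b(F)}\Lambda$ for an Iwahori subgroup $I_b$. A sheaf has \emph{radius at most $r$} if it is supported on the closed substack $|\nu_b|\le r$.

Let $I$ be the standard Iwahori subgroup of $LG$, let $\tilde W$ be the extended affine Weyl group, and put $\Hc=D^b_c(I\backslash LG/I)$. We write $\Delta_w,\nabla_w$ for the standard and costandard perverse sheaves. For $\chi\in X_*(T)$ let $V_\chi$ be the irreducible representation with extremal weight $\chi$, and let $Z_\chi\in\Hc$ be its central sheaf. It is supported on the $\chi$-admissible set, and convolution with it preserves perversity.

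A \emph{standard product} is an element $w=ux\in\tilde W$ of the following form. The element $x$ is $\sigma$-straight, $x\sigma$ permutes a set of simple affine roots generating a finite reflection group, and $u$ lies in this group. We call $w$ \emph{good} if moreover $d(y,w\sigma y)=|\nu_w|$ for some $y$ in the closed base alcove. By He and Nie \cite[\S2]{HN}, every element of $\tilde W$ can be transformed into a good one by steps $w\mapsto rw\sigma(r)$, with $r$ a simple reflection, which do not increase the length.

\begin{theorem}[\cite{Zhu}]\label{thmch}
There is an exact functor $\Ch$ from $\Hc$ to compact sheaves on $\Isoc$ with the following properties.
\begin{enumerate}
\item $\Ch(\Fc*\Fc')\cong\Ch(\Fc'*\sigma\Fc)$. The support of $\Ch(\Fc)$ lies in the closure of the set of classes meeting the support of $\Fc$.
\item For a standard product $w=ux$ of class $b$,
\begin{align*}
\Ch(\Delta_w)&=i_{b!}\cind_{\mathcal P}^{J_b(F)}R\Gamma_c(Y_u)[\ell(u)],\\
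\Ch(\nabla_w)&=i_{b*}\cind_{\mathcal P}^{J_b(F)}R\Gamma(Y_u)[\ell(u)].
\end{align*}
Here $\mathcal P$ is a parahoric subgroup, and $Y_u$ is a Deligne--Lusztig variety of dimension $\ell(u)$ for its reductive quotient. For $u=1$ these sheaves are $i_{b!}\delta_b$ and $i_{b*}\delta_b$.
\end{enumerate}
\end{theorem}

The convolution $\nabla_r*\nabla_r$ is built from $\nabla_1$, $\nabla_r$ and $\nabla_r[1]$. The Deligne--Lusztig reduction therefore gives
\begin{equation}\label{eqDL}
\Ch(\nabla_w)\text{ is built from the }\Ch(\nabla_{w'})[n]\text{ with $w'$ good, }\ell(w')\le\ell(w),\ n\ge0 .
\end{equation}
The dual statement holds for $\Delta_w$. Let $\Cc$ be the thick subcategory generated by the image of $\Ch$. It is generated by the $\Ch(\Delta_w)$ with $w$ good, and also by the $\Ch(\nabla_w)$ with $w$ good. Hence $\Cc$ inherits the gluing along Newton strata, and $i_b^*\Cc$ and $i_b^!\Cc$ generate the same category. In particular, let $Y\in\Cc$. If $i_b^!Y\ne0$, then $\Hom^*(\Ch(\Delta_w),Y)\neq0$ for a good $w$ of class $b$. If $i_b^*Y\ne0$, then $\Hom^*(Y,\Ch(\nabla_w))\ne0$ for such a $w$.

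\begin{lemma}\label{lembounds}
\begin{enumerate}
\item For good $w$, the sheaf $\Ch(Z_\chi*\nabla_w)$ has radius at most $|\chi|+|\nu_w|$.
\item Let $x$ be $\sigma$-straight, and let $\Fc\in\Hc$ be perverse with support of dimension at most $m$ in $LG/I$. Then $\Hom(\Ch(\Delta_x),\Ch(\Fc)[n])=0$ for $n>m-\ell(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $y,y'$ in the closed base alcove, $d(y,vy')$ is a non-decreasing function of $v\in\tilde W$ for the Bruhat order. Indeed, reflecting $vy'$ in a wall that separates it from $y$ does not increase the distance. Choose $y$ with $d(y,w\sigma y)=|\nu_w|$. Let $h$ be in the support of $Z_\chi$ and $g$ in the closure of $IwI$. Then
\[
d(y,hg\sigma y)\le d(y,hy)+d(y,g\sigma y)\le|\chi|+|\nu_w|.
\]
The left hand side is at least $\lim\frac1n d(y,(hg\sigma)^ny)=|\nu_{hg}|$.

(2) The Verdier dual of $\Fc$ has stalks in degrees $\ge-m$. So $\Fc$ is built from objects $\nabla_w[-j]$ with $j\le m-\ell(w)$. Let $w'=u'x'$ be good. By Theorem~\ref{thmch}, $\Hom(\Ch(\Delta_x),\Ch(\nabla_{w'})[n])$ vanishes unless $x$ and $x'$ have the same class and $n\le\ell(u')=\ell(w')-\ell(x)$. Now apply \eqref{eqDL}.
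\end{proof}

\subsection{The dual side}
The stack of unipotent parameters is
\[
\Loc=\{(g,N)\in\Gh\sigma\times\gh\mid \Ad(g)N=pN\}/\Gh .
\]
Let $\Loc^{\rm ur}$ be the substack $N=0$. Let $\Loc_{\Bh}$ be the derived stack defined in the same way from $\Bh\sigma$ and the nilradical of $\operatorname{Lie}\Bh$. Let $\mathrm{St}$ be the derived Steinberg stack of triples $(N,B_1,B_2)$, and let $\widetilde\Loc$ be the derived pullback of the Springer resolution to $\Loc$. We have maps
\[
\Loc\xleftarrow{\ \pi\ }\widetilde\Loc\xrightarrow{\ \gamma\ }\mathrm{St},\qquad \gamma(g,N,B_1)=(N,B_1,gB_1g^{-1}).
\]
Let $\Oc(\chi)$ be the line bundle on $\Gh/\Bh$ whose fibre at $\Bh$ is the character $\chi$. Finally, let $\Sc_\mu$ be the push-forward to $\Isoc$ of the Satake sheaf of $V_\mu$ from the stack of local shtukas with hyperspecial level.

\begin{theorem}[\cite{AB,Bez,Zhu}]\label{thmdual}
There are a monoidal equivalence $\mathbb B\colon\Hc\cong\Coh(\mathrm{St})$ and a fully faithful exact functor $\mathbb L\colon\Cc\to\Coh(\Loc)$ with $\mathbb L\circ\Ch\cong\pi_*\gamma^!\mathbb B$, such that the following hold.
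\begin{enumerate}
\item Convolution with $Z_\chi$ corresponds to tensoring with $V_\chi$.
\item Left and right convolution with the Wakimoto sheaf $L_\chi$ correspond to tensoring with the two pullbacks of $\Oc(\chi)$. If $\chi$ is $\Bh$-dominant, then $L_\chi$ is the standard sheaf of the translation by $\chi$, or by $w_0\chi$, depending on conventions.
\item $\mathbb L\Ch(L_\chi)$ is the push-forward of $\Oc(\chi)$ from $\Loc_{\Bh}$.
\item $\mathbb L\Sc_\mu=V_\mu\otimes\Oc_{\Loc^{\rm ur}}$. The sheaf $\Oc_{\Loc^{\rm ur}}$ is cut out of $\mathbb L\Ch(\Delta_1)$ by the spherical idempotent $e_K$ of the Iwahori--Hecke algebra $\End(\Ch(\Delta_1))$.
\end{enumerate}
\end{theorem}

We have normalised $\Ch(Z_\mu)$ to be supported on $B(G,\mu)$. This differs from \cite{Zhu,YZ} by the Chevalley involution of $\Gh$, and we normalise Satake parameters accordingly.

\subsection{The Igusa sheaf}
By \cite{DHKZ}, the perfection of $S$ is the fibre product over $\Isoc$ of a stack of local shtukas and the perfect Igusa stack. Yang and Zhu use this square to construct a sheaf $\If$ on $\Isoc$, which they call $\If^{\rm can}$.

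\begin{theorem}[\cite{YZ}, and \cite{Zhu} for proper $S$]\label{thmigusa}
\begin{enumerate}
\item For every $b$, the complex $i_b^!\If$ lies in degrees $\le0$. For basic $b\in B(G,\mu)$ it is the space of smooth functions on the zero-dimensional Igusa variety.
\item Base change gives a Hecke equivariant isomorphism
\[
\Hom(\Sc_\mu,\If[n])\cong H_c^{d+n}(S).
\]
The geometric Frobenius corresponds to $p^{fd/2}$ times precomposition with the tautological automorphism $g^f$ of $V_\mu\otimes\Oc_{\Loc^{\rm ur}}$. In the same way $\Ch(Z_\mu)$ computes the compactly supported cohomology of the generic fibre at Iwahori level.
\end{enumerate}
\end{theorem}

Part (2) is stated in \cite{YZ} at Iwahori level, and the hyperspecial form follows by applying $e_K$. Base change also identifies the contribution of the basic class $b\in B(G,\mu)$. The map
\begin{equation}\label{eqgysin}
\Hom(i_b^*\Sc_\mu,i_b^!\If[n])\to\Hom(\Sc_\mu,\If[n])
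\end{equation}
is the Gysin map $H_{d-n}(S^b)\to H_c^{d+n}(S)$. Moreover $i_b^*\Sc_\mu=R\Gamma_c(X_\mu(b))[d]$, so that
\begin{equation}\label{eqhom}
\Hom(i_b^*\Sc_\mu,\delta_b[n])=H_{d-n}(X_\mu(b))^{I_b}.
\end{equation}
Here homology means the colimit of the homology of the projective closed subschemes. A morphism $\delta_b\to i_b^!\If$ is a function on a finite set of uniformisation maps $X_\mu(b)\to S^b$. Composition with it is the corresponding linear combination of push-forwards.

\section{Definition of the weight spaces}\label{secweights}

\subsection{Localisation at $s$}
Fix a very regular $s$, and write $\Pi=\Pi_s$ and $\cf=\cf_s$. The elements of $\Pi$ are linearly independent in $\af$, and $(\alpha,\beta)\le0$ for distinct $\alpha,\beta\in\Pi$.

Let $R$ be the completed local ring of $\TT$ at $s$. Let $\Cc_R$ be obtained from $\Cc$ by applying $\otimes_\TT R$ to morphism complexes and adding direct summands. As $R$ is flat over $\TT$, the functor $\mathbb L$ identifies $\Cc_R$ with a thick subcategory of $\Coh(\Loc_R)$. Semiorthogonal decompositions of $\Cc$ are automatically $\TT$-linear. So the gluing along Newton strata and the statements of Section~\ref{secisoc} carry over to $\Cc_R$. We extend $\RHom(-,\If)\otimes_\TT R$ to $\Cc_R$, and we omit $\mathbb L$ and $\otimes_\TT R$ from the notation.

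The Weyl chambers $C\subset\af$ correspond to the $\sigma$-stable Borel subgroups $v\Bh v^{-1}$ with $v\in W^\sigma$. Let $D_C$ be the set of elements of $\Pi$ that are positive on $C$. Let $\chi_C\in\XX$ be the image of $v\chi$, and put $\rho_C=v\rho$. Every subset of $\Pi$ occurs as some $D_C$.

\begin{lemma}\label{lemlocal}
The ring $R$ is regular of dimension $\rk_FG$, and
\[
\Loc_R\cong\big[\operatorname{Spec}\big(R[N_\alpha\mid\alpha\in\Pi]/(t_\alpha N_\alpha\mid \alpha\in\Pi)\big)\big/\Th^\sigma\big].
\]
Here $\Th^\sigma$ acts trivially on $R$ and with weight $-\alpha$ on $N_\alpha$, and the $t_\alpha$ are part of a regular system of parameters. For $D\subset\Pi$ and $\lambda\in\XX$, let $\Theta(\lambda,D)$ be the structure sheaf of $\{N_\alpha=0\text{ for }\alpha\notin D\}$ tensored with $\lambda$. Then
\[
\Ch(L_\chi)\cong\bigoplus_C\Theta(\chi_C,D_C).
\]
\end{lemma}

\begin{proof}
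By Luna's slice theorem, $[\Gh\sigma/\Gh]_R$ is $\operatorname{Spec}R\times B\Th^\sigma$. Here $R$ is identified with the completed local ring of $\Th^\sigma$ at $1$, and $g=us$ for the universal $u\in\Th^\sigma(R)$. The operator $\Ad(us)-p$ is invertible on every eigenspace of $\Ad(s)$ except the $p$-eigenspace. In that eigenspace each $\alpha\in\Pi$ has multiplicity one, because $s$ permutes the root lines restricting to $\alpha$ cyclically. This proves the first assertion, with $t_\alpha=\alpha(u)-1$.

An $s$-stable parabolic subgroup contains an $s$-stable Borel pair. Its torus is the centraliser of a maximal torus of the centraliser of $s$, so it equals $\Th$. Also $1$ is not an eigenvalue of $s$ on $\gh/\operatorname{Lie}\Th$. Hence the fixed scheme of $us$ on any flag variety of $\sigma$-stable type consists of finitely many constant sections over $R$, given by the $\sigma$-stable parabolic subgroups containing $\Th$. Thus $\Loc_{\Bh,R}$ is a disjoint union indexed by the chambers $C$. The piece for $C$ is cut out of $\operatorname{Spec}R[N_\alpha\mid\alpha\in D_C]$ by the regular sequence $(t_\alpha N_\alpha)_{\alpha\in D_C}$. Now apply Theorem~\ref{thmdual}(3).
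\end{proof}

Write $Y(\lambda)$ for the tensor product of $Y$ with $\lambda\in\XX$. If $\chi$ lifts $\lambda$, then $Y(\lambda)$ is a summand of $V_\chi\otimes Y$. So twisting is an autoequivalence of $\Cc_R$, and $\Theta(\lambda,D)$ is a summand of $\Ch(Z_\chi)$. In particular $\Theta(\lambda,D)$ is supported on classes whose Kottwitz point is the image of $\lambda$. We also have
\[
\Sc_\mu=\bigoplus_\lambda V_\mu(\lambda)\otimes\Theta(\lambda,\emptyset).
\]
This defines \eqref{eqweights}, with $M^{d+n}_{s,\lambda}=\Hom(\Theta(\lambda,\emptyset),\If[n])$.

The next lemma relates twisting to the Newton stratification.

\begin{lemma}\label{lemtranslate}
Let $w$ be good of class $b$, let $N>0$ be sufficiently divisible, and put $\zeta=N\nu_b\in X_*(T)^\sigma$. There are objects $Y_\xi\in\Cc_R$ for $\xi\in W^\sigma\zeta$, and standard products $w^{(n)}$ with dominant Newton point $(nN+1)\nu_b$ and $w^{(0)}=w$, such that
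\[
\Ch(\Delta_{w^{(n)}})\cong\bigoplus_\xi Y_\xi(n\xi)\qquad\text{for all }n\ge0.
\]
\end{lemma}

\begin{proof}
Write $w=ux$ and let $t=(x\sigma)^N$. This is the translation by $N\nu_w$, and it commutes with $u$ and with $w\sigma$. Then $w^{(n)}=t^nw=u(t^nx)$ is a standard product of length $n\ell(t)+\ell(w)$. In particular $\Delta_t*\Delta_w\cong\Delta_w*\sigma\Delta_t$.

Translations in one $W$-orbit are connected by length preserving cyclic shifts. So $\Delta_t\cong U*L_\zeta*U^{-1}$ for an invertible $U\in\Hc$. Put $\Fc=U^{-1}*\Delta_w*\sigma U$. Then
\[
L_\zeta*\Fc\cong\Fc*L_\zeta,\qquad \Ch(L_{n\zeta}*\Fc)\cong\Ch(\Delta_{w^{(n)}}).
\]

Let $(N',B_1,B_2)$ lie in the support of a cohomology sheaf of $\mathbb B\Fc$. Contracting $N'$ by a cocharacter of a maximal torus $T'\subset B_1\cap B_2$ shows that $(0,B_1,B_2)$ lies in the support as well. The fibre there is a non-zero finite-dimensional representation of $T'$. By the first isomorphism it is invariant under twisting by the difference of the characters of $\Oc(\zeta)$ at $B_1$ and at $B_2$. So this difference is zero. This means that $B_1$ and $B_2$ have the same image in $\Gh/\hat P$, where $\hat P$ is the standard parabolic subgroup defined by $\zeta$.

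It follows that the push-forward of $\gamma^!\mathbb B\Fc$ to the $\Gh/\hat P$-bundle over $\Loc_R$ is set-theoretically supported on the fixed locus of $g$. By the proof of Lemma~\ref{lemlocal}, this locus is a disjoint union of sections indexed by $\xi\in W^\sigma\zeta$. Let $Y_\xi$ be the push-forward to $\Loc_R$ of the summand supported on the section $\xi$. The bundle $\Oc(\zeta)$ descends to $\Gh/\hat P$, and on the big cell around this section it is equivariantly isomorphic to the trivial bundle twisted by $\xi$. The projection formula finishes the proof.
\end{proof}

\subsection{Cubes}
A \emph{cube} is a pair $Q=(\lambda,A)$ with $\lambda\in\XX$ and $A\subset\Pi$. We also write $Q$ for the subset $\lambda+\sum_{\alpha\in A}[0,1]\alpha$ of $\af$. Its top vertex is $\lambda^+=\lambda+\sum_{\alpha\in A}\alpha$. Let $c(Q)$ be its centre, and let $\eta(Q)$ be its point closest to $0$. For $\alpha\in A$ it has a lower facet $Q_\alpha^-=(\lambda,A\setminus\alpha)$ and an upper facet $Q^+_\alpha=(\lambda+\alpha,A\setminus\alpha)$.

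For $D\subset\Pi\setminus A$ let $E(Q,D)$ be the structure sheaf of
\[
\{t_\alpha=0\text{ for }\alpha\in A,\quad N_\alpha=0\text{ for }\alpha\notin A\cup D\}
\]
tensored with $\lambda$. For $A=\emptyset$ this is $\Theta(\lambda,D)$. For $\alpha\in A$ there are exact sequences
\begin{align}
0\to E(Q^-_\alpha,D)\xrightarrow{\,t_\alpha\,}E(Q_\alpha^-,D\cup\alpha)\to E(Q,D)\to0,\label{eqlower}\\
0\to E(Q,D)\xrightarrow{N_\alpha}E(Q_\alpha^+,D\cup\alpha)\to E(Q^+_\alpha,D)\to0.\label{equpper}
\end{align}
Hence $E(Q,D)\in\Cc_R$. More precisely, for \emph{each} vertex $\lambda'$ of $Q$, it lies in the thick subcategory generated by the $\Theta(\lambda',D')$ with $D'\subset\Pi$. Iterating \eqref{equpper} gives a morphism
\begin{equation}\label{eqtop}
\Theta(\lambda^+,D)\to E(Q,D)[\,|A|\,]
\end{equation}
whose cone is built from shifts of the $\Theta(\lambda^+,D\cup A')$ with $\emptyset\ne A'\subset A$.

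\section{Newton supports in the superbasic case}\label{secsb}

\subsection{Two inequalities}
We bound Newton points from below and from above. In both cases we twist by a large multiple of a weight and apply Lemma~\ref{lembounds}(1).

\begin{lemma}\label{lemlow}
Let $\zeta\in\af$ satisfy $(\alpha,\zeta)\ge0$ for $\alpha\in D$ and $(\alpha,\zeta)\le0$ for $\alpha\in\Pi\setminus D$. If $i_b^*\Theta(\lambda,D)\ne0$, then $(\lambda,\zeta)\le|\zeta|\,|\nu_b|$.
\end{lemma}

\begin{proof}
By continuity and homogeneity we may assume that $\zeta\in X_*(T)^\sigma$ lies in an open chamber $C$ with $D_C=D$. Choose a good $w$ of class $b$ with $\Hom^*(\Theta(\lambda,D),\Ch(\nabla_w))\ne0$. Twisting by $n\zeta$ gives
\[
\Hom^*\big(\Theta(\lambda+n\zeta,D),\Ch(Z_{n\zeta}*\nabla_w)\big)\ne0 .
\]
For large $n$ we have $\lambda+n\zeta=\chi_C$ with $\chi$ dominant. The source is then a summand of $\Ch(L_\chi)$, which is extended by zero from a stratum whose Newton point has norm $|\lambda+n\zeta|$. Hence $|\lambda+n\zeta|\le n|\zeta|+|\nu_b|$. Square this inequality and let $n\to\infty$.
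\end{proof}

\begin{lemma}\label{lemup}
If $i_b^!E(Q,D)\ne0$, then $|\nu_b|\le|\eta(Q)|$. If equality holds, then $\nu_b$ and $\eta(Q)$ are $W^\sigma$-conjugate in $\af$.
\end{lemma}

\begin{proof}
Put $E=E(Q,D)$. Choose a good $w$ of class $b$ with $\Hom^*(\Ch(\Delta_w),E)\ne0$. In the notation of Lemma~\ref{lemtranslate}, we have $\Hom^*(Y_\xi,E)\ne0$ for some $\xi=N\nu$ with $\nu\in W^\sigma\nu_b$. Therefore $\Hom^*(\Ch(\Delta_{w^{(n)}}),E(n\xi))\ne0$ for all $n\geq 0$.

Let $\lambda'$ be any vertex of $Q$ and let $\chi$ be a lift of it. The sheaves $\Theta(\lambda'+n\xi,D')$ are summands of $\Ch(Z_{\chi+n\xi})$. So $E(n\xi)$ has radius at most $|\chi+n\xi|$, and we obtain
\[
(nN+1)|\nu|\le|\chi+nN\nu| .
\]
Letting $n\to\infty$ gives $|\nu|^2\le(\chi,\nu)=(\lambda',\nu)$. The element $\nu$ does not depend on the vertex. By convexity $|\nu|^2\le(\eta(Q),\nu)$, and both assertions follow from the Cauchy--Schwarz inequality.
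\end{proof}

\subsection{Superbasic pairs}

\begin{definition}
Let $Q=(\lambda,A)$, $D\subset\Pi\setminus A$ and $\eta=\eta(Q)$. The pair $(Q,D)$ is \emph{superbasic} if $\eta$ lies in the relative interior of $Q$, if $(\alpha,\eta)\ge0$ for $\alpha\in D$, and if $(\alpha,\eta)\le0$ for $\alpha\in\Pi\setminus(A\cup D)$.
\end{definition}

For such a pair $\eta$ is orthogonal to $A$. The name comes from the proof of the next lemma.

\begin{lemma}\label{lemsb}
Let $(Q,D)$ be superbasic. There is a unique $b\in B(G)$ whose Kottwitz point is the image of $\lambda$ and whose Newton point is conjugate to $\eta$ in $\af$. It has defect $|A|$, and $\hgt(\lambda^+-\eta)=|A|/2$.
\end{lemma}

\begin{proof}
Uniqueness follows from Kottwitz's classification. After conjugating by $W^\sigma$, the set $A$ defines a standard Levi subgroup $M$ over $F$. Let $b_M\in B(M)$ be the basic class with Kottwitz point $\lambda$. Its Newton point is the projection of $\lambda$ orthogonal to $A$, which is $\eta$. We take $b$ to be the image of $b_M$.

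Write $\lambda^+-\eta=\sum_{\alpha\in A}c_\alpha\alpha$, so that $0<c_\alpha<1$. Suppose that $b_M$ came from the Levi subgroup given by $A'\subsetneq A$. Then $\lambda'-\eta$ would lie in the span of $A'$ for some $\lambda'\in\lambda+\ZZ A$, and some $c_\alpha$ would be an integer. So $b_M$ is superbasic in $M$. Its $\sigma$-centraliser in $M$ is therefore anisotropic modulo the centre. It is a Levi subgroup of $J_b$, whence $\rk_FJ_b=\rk_FG-|A|$.

By \cite[\S3.1]{CKV}, the adjoint group of $M$ is a product of Weil restrictions of groups $\mathrm{PGL}_k$. On such a factor the $c_\alpha$ are the fractional parts of $jr/k$ for $1\le j<k$, with $r$ prime to $k$. Their sum is $(k-1)/2$.
\end{proof}

\begin{proposition}\label{propsb}
Let $(Q,D)$ be superbasic and let $b$ be as in Lemma~\ref{lemsb}. Then $E(Q,D)\cong i_{b!}P$, where $P$ lies in the thick subcategory generated by $\delta_b$ and satisfies $\Hom(P,\delta_b[n])=0$ for $n>0$.
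\end{proposition}

\begin{proof}
Put $E=E(Q,D)$.

\smallskip\noindent{\it Claim 1.} $E\cong i_{b!}P$ for some $P$.

By \eqref{eqtop}, $E$ is built from shifts of the $\Theta(\lambda^+,D\cup A')$ with $A'\subset A$. Lemma~\ref{lemlow} applies to each of them with $\zeta=\eta$, and $(\lambda^+,\eta)=|\eta|^2$. Thus $i_{b'}^*E=0$ if $|\nu_{b'}|<|\eta|$. By Lemma~\ref{lemup}, $E$ has radius at most $|\eta|$. The strata with $|\nu_{b'}|=|\eta|$ are open in the corresponding closed substack, so $i_{b'}^*E=i_{b'}^!E$ on them. By the equality case of Lemma~\ref{lemup} and the condition on Kottwitz points, this vanishes for $b'\ne b$.

\smallskip\noindent{\it Claim 2.} $P$ lies in the thick subcategory generated by $\delta_b$.

The category on the stratum $b$ is generated by compact inductions of cuspidal unipotent representations of parahoric subgroups. Those from Iwahori subgroups are $\delta_b$. The others lie in Bernstein blocks whose cuspidal support is on a non-minimal Levi subgroup \cite{MP}. The centres of these blocks have dimension less than $\rk_FJ_b$.

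Accordingly $P=P'\oplus P''$, where $P'$ is generated by $\delta_b$, and $P''$ is killed by an ideal of $\TT$ whose zero set has dimension less than $\rk_FJ_b$. On the other hand,
\[
\End(P)=\End(E)=R/(t_\alpha\mid\alpha\in A).
\]
By Lemma~\ref{lemsb} this is a domain of dimension $\rk_FJ_b$. Hence $P''=0$.

\smallskip\noindent{\it Claim 3.} $i_b^*\Theta(\lambda^+,D)\cong P[\,|A|\,]$.

By \eqref{eqtop} it suffices to show that $i_b^*\Theta(\lambda^+,D\cup A')=0$ for $\emptyset\ne A'\subset A$. Pick $\alpha\in A'$, and pick $\omega\in\af$ with $(\alpha,\omega)=1$ which is orthogonal to $\Pi\setminus\alpha$. For $\epsilon>0$, the vector $\zeta=\eta+\epsilon\omega$ satisfies the hypothesis of Lemma~\ref{lemlow} for $D\cup A'$. With $c_\alpha>0$ as above,
\[
(\lambda^+,\zeta)-|\zeta|\,|\eta|=\epsilon c_\alpha+O(\epsilon^2).
\]
This is positive for small $\epsilon$, so the stalk vanishes.

\smallskip
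It remains to prove the vanishing of $\Hom(P,\delta_b[n])$. Choose a generic $v\in\af$ orthogonal to $A$ which is positive on $D$ and negative on $\Pi\setminus(A\cup D)$. Choose $v'$ negative on $A$. Let $C$ be the chamber containing $\eta+\epsilon v+\epsilon^2v'$ for small $\epsilon>0$. Then $\eta\in\overline C$ and $D_C=D$, and the elements of $-A$ are simple for $C$.

Let $x$ be a $\sigma$-straight element of class $b$, so that $\ell(x)=\langle2\rho_C,\eta\rangle$. Let $\zeta\in X_*(T)^\sigma$ be deep in $C$, and write $\lambda^++\zeta=\chi_C$ with $\chi$ dominant. By Claim 3,
\[
\Hom(P,\delta_b[n])=\Hom\big(\Theta(\lambda^+,D),\Ch(\nabla_x)[n+|A|]\big).
\]
After twisting by $\zeta$, this is a summand of
\[
\Hom\big(\Ch(L_\chi),\Ch(Z_\zeta*\nabla_x)[n+|A|]\big).
\]
Here $L_\chi$ is the standard sheaf of a $\sigma$-straight element of length $\langle2\rho_C,\lambda^++\zeta\rangle$. The sheaf $Z_\zeta*\nabla_x$ is perverse, with support of dimension at most $\langle2\rho_C,\zeta+\eta\rangle$. By Lemma~\ref{lembounds}(2) the group vanishes as soon as
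\[
n+|A|>\langle2\rho_C,\eta-\lambda^+\rangle=2\hgt(\lambda^+-\eta).
\]
The right hand side equals $|A|$ by Lemma~\ref{lemsb}.
\end{proof}

For $P$ in the thick subcategory generated by $\delta_b$, composition gives an isomorphism
\begin{equation}\label{eqtensor}
\RHom(\delta_b,i_b^!\If)\otimes^L_{\End(\delta_b)}\RHom(P,\delta_b)\cong\RHom(P,i_b^!\If).
\end{equation}
Since $\delta_b$ is projective, the first factor lies in degrees $\le0$ by Theorem~\ref{thmigusa}(1). We obtain the following.

\begin{corollary}\label{corsb}
If $(Q,D)$ is superbasic, then $\Hom(E(Q,D),\If[n])=0$ for $n>0$. \qed
\end{corollary}

\section{Reduction to the superbasic case}\label{secred}

From now on $b$ is again the basic element of $B(G,\mu)$.

\begin{proposition}\label{propred}
Let $\lambda\in\XX$ lie in $\cf$. Then $\Theta(\lambda,\emptyset)$ is built from objects $E(Q,D)[n]$, where $(Q,D)$ is superbasic, the vertices of $Q$ lie in $\lambda+\ZZ\Pi$, and
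\[
\eta(Q)\in\cf,\qquad n\le2\hgt\lambda-2\hgt\eta(Q).
\]
\end{proposition}

\begin{proof}
We consider only cubes with vertices in $\lambda+\ZZ\Pi$. They are boxes in the span of $\Pi$, on which we use the coordinates given by $\Pi$. Let $y_+$ denote the coordinatewise positive part of $y$. Since distinct elements of $\Pi$ have non-positive inner product,
\begin{equation}\label{eqobtuse}
(y,y_+)\ge|y_+|^2 .
\end{equation}
Call a pair $(Q,D)$ with edge set $A$ \emph{descending} if $Q$ meets $\cf$, and if there is a point $y\in Q$ on no upper facet with $(\alpha,y)\ge0$ for all $\alpha\in A\cup D$. We call $y$ a witness.

\smallskip\noindent{\it Claim 1.} If $(Q,D)$ is descending, then $\eta=\eta(Q)$ lies in $\cf$ and is a witness.

As the box $Q$ meets $\cf$, it contains $\eta_+$. By \eqref{eqobtuse} we have $|\eta_+|\le|\eta|$, so $\eta=\eta_+$.

Let $y$ be a witness and put $z=(\eta-y)_+$. This is a non-negative combination of $A$, and $\eta-z\in Q$. By \eqref{eqobtuse},
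\[
(\eta,z)=(y,z)+(\eta-y,z)\ge|z|^2 .
\]
Hence $|\eta-z|^2\le|\eta|^2-|z|^2$, and $z=0$. So $y-\eta$ is a non-negative combination of $A$. It follows that $\eta$ lies on no upper facet, and that $(\alpha,\eta)\ge(\alpha,y)\ge0$ for $\alpha\in D$. For $\alpha\in A$, the point $\eta+\epsilon\alpha$ lies in $Q$ for small $\epsilon>0$, so minimality gives $(\alpha,\eta)\ge0$.

\smallskip\noindent{\it Claim 2.} If $(Q,D)$ is descending, then $E(Q,D)$ is built from objects $E(Q',D')[n]$ with $(Q',D')$ descending and superbasic, and with $n\le2\hgt c(Q)-2\hgt c(Q')$.

We use lexicographic induction on $(|\eta(Q)|,|A|,-|D|)$. This is possible because only finitely many cubes meet a given ball. If $(Q,D)$ is not superbasic, then by Claim 1 one of the following cases occurs.

\emph{Case 1: $\eta$ lies on a lower facet $Q^-_\alpha$.} The pairs $(Q^-_\alpha,D\cup\alpha)$ and $(Q_\alpha^-,D)$ are descending with witness $\eta$, and they precede $(Q,D)$. By \eqref{eqlower}, $E(Q,D)$ is built from $E(Q_\alpha^-,D\cup\alpha)$ and $E(Q_\alpha^-,D)[1]$. Since $2\hgt c(Q)-2\hgt c(Q^-_\alpha)=1$, the claim follows by induction.

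\emph{Case 2: $\eta$ is interior, and $(\alpha,\eta)>0$ for some $\alpha\in\Pi\setminus(A\cup D)$.} Let $\tilde Q$ be the cube with $\tilde Q^+_\alpha=Q$. The pair $(Q,D\cup\alpha)$ is descending with witness $\eta$. The pair $(\tilde Q,D)$ is descending with witness $\eta-\epsilon\alpha$ for small $\epsilon>0$, and $|\eta(\tilde Q)|<|\eta|$. So both precede $(Q,D)$. By \eqref{equpper}, $E(Q,D)$ is built from $E(Q,D\cup\alpha)$ and $E(\tilde Q,D)[1]$. Since $2\hgt c(Q)-2\hgt c(\tilde Q)=1$, the claim follows again.

\smallskip
Finally, the pair $((\lambda,\emptyset),\emptyset)$ is descending, and for a superbasic pair we have $\hgt c(Q')=\hgt\eta(Q')$ by Lemma~\ref{lemsb}. The two claims now give the proposition.
\end{proof}

To produce algebraic cycles we intersect $X_\mu(b)$ with Iwahori orbits. These intersections were used in \cite{XZ,Nie}, and for superbasic $b$ they are the cells of \cite{HV}. Represent $b$ by an element $\tau$ of length zero, so that $I_b=I\cap J_b(F)$. Put $K=L^+G$, and let $X_v=X_\mu(b)\cap Ip^vK/K$ for $v\in X_*(T)$.

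\begin{lemma}\label{lemalg}
The space $H_*(X_\mu(b))^{I_b}$ is spanned by classes of algebraic cycles, one on the closure of each non-empty $X_v$.
\end{lemma}

\begin{proof}
Let $U$ be the quotient of the pro-unipotent radical of $I$ by a small $\tau\sigma$-stable congruence subgroup. The preimage $\tilde X_v$ of $X_v$ under $U\to Ip^vK/K$ is a torsor over $X_v$ under a connected unipotent group. It is also the preimage under the Lang map $u\mapsto u^{-1}\tau\sigma(u)\tau^{-1}$ of
\[
Y=\{u\in U\mid u\tau\sigma(p^v)K\in p^vKp^\mu K/K\}.
\]
In turn, $Y$ is a torsor under a connected unipotent group over the intersection of an $I$-orbit with $p^vKp^\mu K/K$. As $\mu$ is minuscule, the latter variety is a flag variety, on which $I\cap p^vKp^{-v}$ acts through a Borel subgroup. The intersection is a union of Schubert cells with at most one $T$-fixed point. So it is empty or an affine space.

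We have $Y=U^{\tau\sigma}\backslash\tilde X_v$. It follows that for non-empty $X_v$, the $I_b$-invariant Borel--Moore homology of $X_v$ is one-dimensional and is spanned by a top-dimensional cycle. These groups lie in even degrees. Hence the long exact sequences of the stratification break into short ones, and the closures of these cycles give a basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Clearly (1) is contained in (2).

By \eqref{eqgysin}, the space (2) is the sum of its intersections with the weight spaces. If its $\lambda$-part is non-zero, then $i_b^*\Theta(\lambda,\emptyset)\ne0$. By Lemma~\ref{lemlow}, $(\lambda,\zeta)\le0$ for every $\zeta$ which is non-positive on $\Pi$. This says that $\lambda\in\cf$.

The centre of $G(F)$ acts on $H^*_c(S)$ through a finite quotient. So for $\lambda\in\cf$, the Frobenius eigenvalues on $H_c^*(S)_{s,\lambda}$ have weight $d+2\hgt\lambda$. Since $S^b$ is proper, Deligne's bounds show that the image of the Gysin map in $H_c^j(S)$ is pure of weight $j$. Hence (2) is contained in (3). For proper $S$, purity of $H^j(S)$ gives the last assertion of the theorem.

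It remains to show that (3) is contained in (1). Let $\lambda\in\cf$ be a weight of $V_\mu$. Put $a=2\hgt\lambda$ and $\Theta=\Theta(\lambda,\emptyset)$, and let $j$ be the inclusion of the non-basic locus. By Propositions~\ref{propred} and~\ref{propsb}, $j_!j^*\Theta$ is built from those pieces $E(Q,D)[n]$ for which $\eta(Q)\ne0$. For these pieces $\hgt\eta(Q)>0$, because $\eta(Q)\in\cf$. Thus $n<a$, and Corollary~\ref{corsb} gives
\[
\Hom(j_!j^*\Theta,\If[a])=0 .
\]
So every morphism $\Theta\to\If[a]$ comes from a morphism $i_b^*\Theta\to i_b^!\If[a]$.

The complex $i_b^*\Theta$ is built from the remaining pieces, for which $n\le a$. By Proposition~\ref{propsb} it lies in the thick subcategory generated by $\delta_b$, and $\RHom(i_b^*\Theta,\delta_b)$ lies in degrees $\le a$. By \eqref{eqtensor}, every morphism $i_b^*\Theta\to i_b^!\If[a]$ is therefore a sum of composites
\[
i_b^*\Theta\to\delta_b[a]\to i_b^!\If[a].
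\]

Now let $H'\subset H_c^{d+a}(S)$ be the image of $\Hom(i_b^*\Sc_\mu,\delta_b[a])\otimes\Hom(\delta_b,i_b^!\If)$, formed before tensoring with $R$. It is a finite-dimensional $\TT$-submodule, so it contains its generalised eigenspace $H'_s$. We have just shown that $H_c^{d+a}(S)_{s,\lambda}\subset H'_s$. By \eqref{eqhom} and Lemma~\ref{lemalg}, $H'$ is spanned by push-forwards to $S^b$ of algebraic cycles on $X_\mu(b)$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{corcomp} and~\ref{cortate}]
Corollary~\ref{cortate} and the first assertion of Corollary~\ref{corcomp} follow directly from the theorem.

Suppose that $V_\mu$ has weights in the span of $\Pi$. Since $\Pi$ is part of a basis of the relative root lattice, they lie in a single coset of $\ZZ\Pi$. Let $\lambda_s$ be the element of this coset whose coordinates lie in $[0,1)$. It is the unique element of minimal height in the intersection of the coset with $\cf$. For a chamber in which the elements of $-\Pi$ are simple, all coordinates of $\lambda_s$ with respect to the simple roots lie in $(-1,0]$. This is the characterisation of $\lambda_G(b)$ in \cite[\S2]{HV}. So $\lambda_s$ is conjugate to $\lambda_G(b)$, which is a weight of $V_\mu$ by \cite{HV}.

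Let $A\subset\Pi$ be the support of $\lambda_s$. The cube $Q$ with top vertex $\lambda_s$ and edge set $A$ contains $0$ in its relative interior, so $(Q,\emptyset)$ is superbasic. Lemma~\ref{lemsb} gives $2\hgt\lambda_s=|A|=\defect(b)$. The components of $S^b$ span the image of the Gysin map in degree $d+\defect(b)$. By the theorem, the $s$-part of this image is $H_c^{d+\defect(b)}(S)_{s,\lambda_s}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propinj}]
Keep $Q$ and $A$ from the previous proof. By Claims 1 and 3 in the proof of Proposition~\ref{propsb}, the morphism \eqref{eqtop} is the unit $\Theta(\lambda_s,\emptyset)\to i_{b*}i_b^*\Theta(\lambda_s,\emptyset)$. So it suffices to show that $\Hom^*(\Theta(\lambda_s,A'),\If)_{\mathfrak m}=0$ for $\emptyset\ne A'\subset A$. For $\defect(b)=0$ there is no such $A'$.

Let $\mathbf H=\End(\Ch(\Delta_1))$ be the Iwahori--Hecke algebra over $R$, and let $e\in\mathbf H$ be the projector onto a summand $\Theta(0,A')$. The group in question is a summand of the $e$-part of the cohomology at Iwahori level. So we need only show that $e$ kills every simple spherical $\mathbf H$-module.

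Every composite $\Theta(0,\emptyset)\to\Theta(0,A')\to\Theta(0,\emptyset)$ is multiplication by an element of $R$ divisible by $\prod_{\alpha\in A'}t_\alpha$. Hence $e_K\mathbf He\mathbf He_K$ acts as zero on every simple module. A simple module on which $e_K$ is non-zero is therefore killed by $e$.
\end{proof}

\end{document}
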